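# Gaussian eigenvalue fluctuations of random regular graphs on all mesoscopic scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a uniformly random $d$-regular graph on $N$ vertices, with $d\ge3$ fixed, we prove the central limit theorem for bulk linear eigenvalue statistics, with the GOE variance, on every scale $N^{-1}\ll\eta\ll1$. It was previously known for $\eta\gg1/\log N$. We also prove the Dyson–Mehta law for the number variance, and Gaussian fluctuations of individual bulk eigenvalues and of the log-determinant. The main tool is a self-contained local Kesten–McKay law in the bulk, with error $C/(N\eta)$ in every $L^p$.

## 1. Introduction

Fix $d\ge3$ and put $q=d-1$. Let $A$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $N$ vertices. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H=A/\sqrt q$. Their limiting distribution is the Kesten–McKay law $\varrho$, with density
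$$\rho(x)=\frac{dq\sqrt{4-x^2}}{2\pi(d^2-qx^2)},\qquad |x|\le2 .$$

### Previous results

* On the macroscopic scale, linear statistics are governed by short cycles and are not Gaussian. This is due to Dumitriu–Johnson–Pal–Paquette [8] for the permutation model and to Johnson [17] for the uniform model.
* Lee [19] proved a CLT with the GOE variance for $(\log N)^{-1}\ll\eta\ll1$ and test functions with $\widehat g\in C_c^\infty$. He left the full mesoscopic range open.
* Local laws were proved by Bauerschmidt–Huang–Yau [2] and Huang–Yau [15]. Huang–McKenzie–Yau [14] located the bulk eigenvalues to within $N^{-1+\epsilon}$, which controls eigenvalue counts up to $N^\epsilon$.
* Bulk universality was proved by OpenAI [20] and by He–Huang–Wang [12], the latter using [5]. These are limit theorems, without rates, for windows of length $O(1/N)$.

To my knowledge, the CLT was open at every scale $\eta=N^{-a}$ with $0<a<1$. So were the asymptotics of the number variance on these scales and the limit law of a single bulk eigenvalue.

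### New results

Fix $\kappa>0$. Energies, intervals and indices may depend on $N$ unless stated otherwise.

**Theorem 1 (CLT on all mesoscopic scales).** Let $|E|\le2-\kappa$, $\eta\to0$ and $N\eta\to\infty$. Let $g$ be real, and either in $C_c^2(\mathbb R)$ or Schwartz. Then
$$\sum_i g\Big(\frac{\lambda_i-E}{\eta}\Big)-N\int g\Big(\frac{x-E}{\eta}\Big)\varrho(dx)$$
converges, in law and with all moments, to a centered Gaussian of variance
$$V_g=\frac1{2\pi^2}\int|t|\,|\widehat g(t)|^2dt,\qquad \widehat g(t)=\int e^{-itx}g(x)\,dx .$$

This contains the theorem of [19]. Next, let $\mathcal N(I)$ be the number of eigenvalues in $I$.

**Theorem 2 (Dyson–Mehta law).** Let $I=(E_1,E_2]\subset[-2+\kappa,2-\kappa]$ with $N|I|\to\infty$. Then
$$\mathbb E\,\mathcal N(I)=N\varrho(I)+O(1),\qquad \operatorname{Var}\mathcal N(I)=\Big(\frac2{\pi^2}+o(1)\Big)\log(N|I|).$$
The standardized count converges to a standard Gaussian, in law and with all moments.

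For $\operatorname{Im}z>0$ put
$$L(z)=\sum_i\log(\lambda_i-z)-N\int\log(x-z)\varrho(dx),$$
with the principal logarithm. Define $\gamma_i$ by $\varrho((-\infty,\gamma_i])=i/N$.

**Theorem 3 (log-correlated fluctuations).**

(a) Let $E_1,\dots,E_k\in[-2+\kappa,2-\kappa]$ satisfy $-\log(|E_a-E_b|+N^{-1})/\log N\to c_{ab}$. Then the real and imaginary parts of $(L(E_a+i/N))_a/\sqrt{\log N}$ converge to two independent centered Gaussian vectors with covariance $(c_{ab})$.

(b) Let $i_1,\dots,i_k\in[\kappa N,(1-\kappa)N]$ satisfy $1-\log(1+|i_a-i_b|)/\log N\to c_{ab}$. Then
$$\Big(\frac{\pi N\rho(\gamma_{i_a})}{\sqrt{\log N}}(\lambda_{i_a}-\gamma_{i_a})\Big)_a$$
converges in law to a centered Gaussian vector with covariance $(c_{ab})$.

(c) For fixed $E\in(-2,2)$,
$$\frac{\log|\det(H-E)|-N\int\log|x-E|\,\varrho(dx)}{\sqrt{\log N}}$$
converges in law to a standard Gaussian.

These are the laws known for the GOE; see [9, 11, 21, 6]. They follow from two estimates on
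$$X(z)=\operatorname{Tr}(H-z)^{-1}-N\mu(z),\qquad \mu(z)=\int\frac{\varrho(dx)}{x-z}.$$
Write $\|\cdot\|_p$ for the $L^p$ norm.

**Theorem 4 (optimal local law).** For each $p$ there is $C=C(d,p)$ with the following property. If $0<\kappa<1$ and $z=E+i\eta$ satisfies $\eta>0$, $|E|\le1/\kappa$ and $\operatorname{dist}(z,\mathbb R\setminus(-2,2))\ge\kappa$, then
$$\|X(z)\|_p\le\frac{C\kappa^{-C}}{\eta(1+\eta)} .$$

Put $\mathcal K(z,w)=-2/(z-w)^2$ if $z,w$ lie in opposite half-planes, and $\mathcal K(z,w)=0$ otherwise.

**Theorem 5 (Wick formula).** Let $|\operatorname{Re}z_j|\le2-\kappa$ and $\eta_j=|\operatorname{Im}z_j|\in[N^{-1},1]$ for $0\le j\le r$. Put $\varepsilon=\max_j(\eta_j+(N\eta_j)^{-1})$. There are $C,\delta>0$, depending only on $d,r,\kappa$, such that
$$\Big|\mathbb E\prod_{j}\eta_jX(z_j)-\sum_{\text{pairings}}\ \prod_{\{i,j\}}\eta_i\eta_j\mathcal K(z_i,z_j)\Big|\le C\varepsilon^\delta .$$

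Fluctuations at the spectral edge are not treated. The only results on random regular graphs that we import are that the configuration model is simple with probability bounded below [4] and, for Theorem 3(c) alone, the main theorem of [12].

### Method and credits

We cut a bounded number of random edges and attach infinite trees to the loose ends. The non-backtracking resolvent between the loose ends is a scattering matrix $S$ with three useful properties:

1. It is bounded deterministically, however small $\eta$ is.
2. Its law is exactly exchangeable.
3. The matrix that glues the graph back together has zero diagonal, so a single large entry of $S$ can be controlled.

Switchings and tree extensions were brought to this subject in [3, 2, 15]. Loop equations derived from switchings appear in [14, 5, 12]. We also use the Ihara–Bass formula [1], the idea of attaching leads to a graph [18], and Chatterjee's moment argument for exchangeable pairs [7]. The contraction in Section 4 is in the spirit of [10]. The route from loop equations to limit theorems follows [16, 13, 6].

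## 2. The non-backtracking resolvent

### Conventions

Give each vertex $d$ half-edges, $n=Nd$ in all. Let $P$ be a uniformly random perfect matching of the half-edges, viewed as a permutation matrix. Write $\bar h$ for the partner of $h$ and $x(h)$ for its vertex. Let $\iota$ be the $N\times n$ incidence matrix.

In Sections 2–7, $A=\iota P\iota^T$, and $\mathbb E$ refers to this configuration model. Conditioning on simplicity gives the uniform model. That event has probability at least $c(d)>0$ by [4], so $L^p$ bounds transfer to the uniform model.

Assume $\kappa\le1/(2d^3)$. In Sections 2–6, $z=E+i\eta$ lies in
$$\mathbb D_\kappa=\{z:\ |E|\le1/\kappa,\ \ \kappa/N\le\eta\le1/\kappa,\ \ \operatorname{dist}(z,\mathbb R\setminus(-2,2))\ge\kappa\}.$$
Put $\Phi=(N\eta)^{-1}$ and $\varepsilon=\Phi+\eta$. The disc of radius $\kappa^2\eta/2$ about $z$ lies in $\mathbb D_{\kappa/2}$, which allows Cauchy estimates.

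Constants $C$ and $1/c$ are at most $C_*\kappa^{-C_*}$, where $C_*$ depends only on $d$ and the moment order. This dependence on $\kappa$ is needed later only for Schwartz test functions. Exponents $\delta,\nu>0$ depend only on $d$ and the moment order. We write $Z=O_*(a)$ if $\|Z\|_p\le Ca$ for each fixed $p$; an exponent $\delta$ occurring in $a$ may depend on $p$.

Let $m=m(z)$ solve $m^2+zm+1=0$ with $\operatorname{Im}m>0$, and put $u=-m/\sqrt q$. Then $|m|\le\min(1,1/\eta)$ and
$$qu^2=m^2,\qquad \mu=\frac m{1-u^2}=\frac1{-z-dm/q},\qquad u'(z)=\frac{um}{1-m^2}.$$
On $\mathbb D_\kappa$ we have $\operatorname{Im}m\ge c$. Hence $|\mu|$, $|1-m^2|$ and $|q^{-1}-u|$ are all at least $c$. Also $c/N\le\Phi\le C$.

**Lemma 2.1.** Let $T_k$ be the number of vertices whose induced ball of radius $k$ contains a cycle, counting loops and double edges. Then $\|T_k\|_p\le C(d,p)d^{2k}$.

*Proof.* Take $p$ an integer. If $T_k\ge2pd^{2k+1}$, there are at least $(T_k/2)^p$ ordered $p$-tuples of such vertices with disjoint balls.

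For a given tuple, expose the balls breadth-first, in at most $M=pd^{k+2}$ steps. At least $p$ steps must hit a vertex already seen. Each step does so with conditional probability $O(M/N)$. The expected number of such tuples is therefore at most $O(M^2)^p$. ∎

### Partial matchings

Let $Q$ be a partial matching, viewed as a symmetric $0/1$ matrix. Its unmatched half-edges are called *ports*. Let $\Pi$ be the diagonal $N\times N$ matrix counting the ports at each vertex. Put $\Sigma=\iota^T\iota-1$, so that $\Sigma^{-1}=\iota^T\iota/q-1$. Define
$$G^Q=\Big(\frac{\iota Q\iota^T}{\sqrt q}-z-\frac mq\Pi\Big)^{-1},\qquad R^Q=(\Sigma^{-1}-uQ)^{-1},\qquad W=(1+uQ)^{-1}.$$
Thus $G^Q$ is the Green function with an infinite tree attached at each port.

The matrix $W$ equals $(1-uQ)/(1-u^2)$ on matched half-edges and $1$ on ports. Hence $\iota W\iota^T-q=\mu\,(G^Q)^{-1}$. Woodbury's formula shows that $R^Q$ exists and
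$$R^Q=-W+\mu^{-1}W\iota^TG^Q\iota W.\tag{2.1}$$
All these matrices are symmetric. For $|u|<1/q$,
$$R^Q=\sum_{j\ge0}u^j\Sigma(Q\Sigma)^j.\tag{2.2}$$
The $j$th term counts non-backtracking walks of length $j$, and $\|\Sigma\|_{\rm op}=q$.

**Lemma 2.2.**

(a) $\|R^Q\|_{\rm op}\le C/\eta$.

(b) If $a,b$ are ports of $Q$, then $|R^Q_{ab}|\le C_0$ and $n^{-1}\sum_h|R^Q_{ah}|^2\le C\Phi$.

(c) Obtain $Q'$ from $Q$ by deleting a bounded number of edges, and let $\mathcal B$ be the set of their half-edges. Let $a$ be a port of $Q$ and put $r=\max_{b\in\mathcal B}|R^Q_{ab}|$. Then $|R^{Q'}_{ab}|\le Cr$ for $b\in\mathcal B$, and $|R^{Q'}_{aa}-R^Q_{aa}|\le Cr^2$.

*Proof.* We have $\|G^Q\|_{\rm op}\le1/\eta$ and the Ward identity
$$\operatorname{Im}G^Q_{xx}=\sum_y\Big(\eta+\frac{\operatorname{Im}m}q\Pi_{yy}\Big)|G^Q_{xy}|^2 .$$
If $x$ carries a port, the term $y=x$ gives $|G^Q_{xx}|\le q/\operatorname{Im}m$. The whole sum is then bounded, and (2.1) gives (a) and (b).

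For (c), use $R^Q=R^{Q'}+uR^{Q'}(Q-Q')R^Q$. Its $(b,a)$ entry, together with (b) for $Q'$, gives the first bound. Its $(a,a)$ entry then gives the second. ∎

### The uncut graph

Write $R=R^P$ and $G=(H-z)^{-1}$. The identity $R=\Sigma+u\Sigma PR$ reads
$$R_{hk}=\Sigma_{hk}+u\sum_{h'\ne h,\ x(h')=x(h)}R_{\overline{h'}k}.\tag{2.3}$$
Using $u\,\iota P\iota^T=-mH$ and $-mz=1+m^2$, we compute
$$\iota W^2\iota^T=\frac{d-2}{1-u^2}+\frac{2m(H-z)}{(1-u^2)^2},\qquad u\,\iota WPW\iota^T=\frac{1-m^2}{1-u^2}-\frac{(1+u^2)m(H-z)}{(1-u^2)^2}.$$
Inserting these in (2.1) gives the first two identities below. The third follows from the definition of $R$.
$$\operatorname{Tr}R=\frac{d-2}mX,\qquad X=u'\operatorname{Tr}PR,\qquad R\mathbf 1=\frac{\mathbf 1}{q^{-1}-u}.\tag{2.4}$$
In particular, $X=-\partial_z\log\det(\Sigma^{-1}-uP)$.

Let $G_{[h]}$ be the restriction of $G$ to $\{x(h),x(\bar h)\}$, and put $\Gamma_h=1+\|G_{[h]}\|_{\rm op}$. By (2.1) and the Ward identity,
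$$|R_{hh}|+|R_{h\bar h}|\le C\Gamma_h,\qquad n^{-1}\sum_k|R_{hk}|^2\le C\Phi\,\Gamma_h .\tag{2.5}$$
Conversely, solving (2.1) for $\iota^TG\iota$ gives
$$\Gamma_h\le C(1+|R_{hh}|+|R_{h\bar h}|+|R_{\bar h\bar h}|).\tag{2.6}$$
The Ward identity also gives $\|\partial_\eta G_{[h]}\|_{\rm op}\le\|G_{[h]}\|_{\rm op}/\eta$. Hence
$$\eta\mapsto\eta\,\Gamma_h(E+i\eta)\ \text{ is nondecreasing.}\tag{2.7}$$

## 3. Random cuts

Choose half-edges $h_0,k_1,\dots,k_4$ uniformly, independently of each other and of $P$. Write $\langle\cdot\rangle$ for the average over these choices with $P$ fixed. From now on $\mathbb E$ includes this average.

Let $o=x(h_0)$, and let $h_1,\dots,h_q$ be the other half-edges at $o$, in cyclic order. Give $\bar h_i$ the *label* $o_i$, and give $k_j,\bar k_j$ the labels $j,\bar j$. The $d+8$ labels form five *pieces*:
$$\{o_0,\dots,o_q\}\ \text{(the star)},\qquad\{1,\bar1\},\ \dots,\ \{4,\bar4\}.$$
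Given $P$, the pieces are independent and every labelled half-edge is uniform.

Let $\Omega$ be the event that the $d+4$ edges through $h_0,\dots,h_q,k_1,\dots,k_4$ are distinct. Then
$$\tau:=\langle1_{\Omega^c}\rangle\le C(1+T_0)/N=O_*(1/N).$$
On $\Omega$, let $Q$ be $P$ with these edges deleted, and let $S$ be the restriction of $R^Q$ to the labelled ports. Off $\Omega$, put $S=0$. In either case, let $\hat R$ be the matrix of entries of $R$ between the labelled half-edges.

For these small matrices, $\|\cdot\|$ is the Hilbert–Schmidt norm. All entries of $S$ are bounded by $C_0$.

**Exchangeability.** A configuration in $\Omega$ is equivalent to the data of $Q$, $h_0$, and an arbitrary labelling of the $d+8$ ports of $Q$ that are not at $o$. A permutation $\pi$ of the labels therefore acts as a measure-preserving bijection of $\Omega$. Let it act trivially off $\Omega$.

We denote this action by a superscript $\pi$. Thus $S^\pi_{ab}=S_{\pi(a)\pi(b)}$, and $P^\pi$ differs from $P$ in a bounded number of edges.

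**Gluing.** Define a symmetric matrix $J$ by $J_{o_io_j}=u^2$ for $i\ne j$, by $J_{j\bar j}=u$, and by zero elsewhere. On $\Omega$,
$$\hat R=S+SJ\hat R,\qquad \det(\Sigma^{-1}-uP)=\det(\Sigma^{-1}-uQ)\det(1-JS).\tag{3.1}$$

To see this, note that $o$ is isolated in $Q$. So on the ports, $R^Q=S\oplus\Sigma_o$, where $\Sigma_o$ is the block of $\Sigma$ at $o$. Restrict $R=R^Q+uR^Q(P-Q)R$ to the labels, and substitute $R_{h_ib}=u\sum_{j\ne i}\hat R_{o_jb}$ from (2.3). This gives the first identity. The second is the Schur complement formula for $\det(1-u(P-Q)R^Q)$ with respect to the ports at $o$.

Iterating (3.1) gives $\hat R=S+SJS(1+J\hat R)$. Hence, on $\Omega$,
$$\|SJS\|\le c\quad\Longrightarrow\quad\hat R=S+O(\|SJS\|).\tag{3.2}$$
Also on $\Omega$, (2.3) gives
$$R_{h_0h_0}=u^2\sum_{i,j=1}^q\hat R_{o_io_j},\qquad R_{h_0k_2}=u\sum_{i=1}^q\hat R_{o_i2}.\tag{3.3}$$

Put $v=\langle\|S\|^2\rangle$. The next lemma says that exchangeability nearly holds conditionally on $P$.

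**Lemma 3.1.** Let $\phi$ be a fixed polynomial in the entries of $S$ and their conjugates. Let $f=\langle\phi(S)-\phi(S^\pi)\rangle$, and let $p$ be even. Then $\|f\|_p\le C\Phi^{1/2}$. If all terms of $\phi$ have degree at least two, then $\|f\|_p\le C(\Phi\|v\|_p)^{1/2}$.

*Proof.* We may assume that $\phi$ is real and, by telescoping, that $\pi$ is a transposition.

Suppose $P$ and $P'$ differ in a bounded number of edges, and use the same $h_0,k_1,\dots,k_4$ for both. Outside a fraction $O(1/N)$ of these choices, the labelled half-edges coincide, and $\Omega$ holds for both or for neither. When it holds, (3.1) and its transpose give
$$S-S'=(1-SJ)(\hat R-\hat R')(1-JS').$$
The matrix $R-R'$ has bounded rank, so its trace norm is at most $C/\eta$. Every labelled half-edge is uniform, so the singular value decomposition and Cauchy–Schwarz give $\langle\|\hat R-\hat R'\|\rangle\le C\Phi$. Therefore $|f(P)-f(P')|\le C\Phi$.

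Put $Z=\phi(S)-\phi(S^\pi)$. Since $Z^\pi=-Z$,
$$\mathbb Ef^p=\mathbb E[f^{p-1}Z]=\tfrac12\mathbb E\big[(f^{p-1}-(f^\pi)^{p-1})Z\big]\le C\Phi\,\mathbb E\big[f^{p-2}\langle|Z|\rangle\big].$$
Now apply Hölder's inequality, using $\langle|Z|\rangle\le C$ in the first case and $\langle|Z|\rangle\le Cv$ in the second. ∎

## 4. The second moment of $S$

**Proposition 4.1.** $v=O_*(\Phi)$.

*Proof.* Let $\mathcal R$ denote any random variable satisfying $\|\mathcal R\|_p\le C(\Phi+(\Phi\|v\|_p)^{1/2})$ for each even $p$.

*Step 1: decoupling.* Let $Q_1$ be $P$ with only the edge through $k_1$ deleted, and put $s_{k_1}=R^{Q_1}_{k_1k_1}$. Given $P$, each of the other deleted half-edges is uniform and independent of $k_1$. Lemma 2.2(b),(c) gives
$$\langle|S_{12}|^2\rangle\le C\Phi,\qquad\langle|S_{11}-s_{k_1}|\rangle\le C(\Phi+\tau).$$
The same holds for $S_{22}$ and $s_{k_2}$. Given $P$, the variables $s_{k_1},s_{k_2}$ are bounded, independent and identically distributed.

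Put $s=\langle S_{11}\rangle$ and $v_1=\langle|S_{11}|^2\rangle$. Lemma 3.1 now gives, for all labels $a\ne b$,
$$\langle|S_{ab}|^2\rangle=\mathcal R,\qquad |\langle S_{aa}\rangle-s|^2=\mathcal R,\qquad\langle|S_{aa}|^2\rangle=v_1+\mathcal R,$$
$$\langle S_{aa}\overline{S_{bb}}\rangle=|s|^2+\mathcal R,\qquad\langle|S_{aa}S_{bb}|^2\rangle=v_1^2+\mathcal R .$$

*Step 2: a self-consistent inequality.* Put
$$\Delta=1_{\Omega^c}+\sum_{a\ne b}\big(|S_{ab}|+|S_{aa}S_{bb}|\big).$$
By Step 1, $\langle\Delta^2\rangle\le Cv^2+\mathcal R$. Because $J$ has zero diagonal, $\|SJS\|\le C\Delta$.

Let $\psi$ be the nearest-point projection of $\mathbb C$ onto the disc of radius $C_0$. Then
$$\psi(R_{k_1k_1})=S_{11}+O(\Delta),\qquad\psi(R_{h_0h_0})=u^2\sum_{i=1}^qS_{o_io_i}+O(\Delta).$$
For $\Delta\le c$ this follows from (3.2) and (3.3). Otherwise it holds by boundedness.

Given $P$, the two left-hand sides have the same law. Comparing their means, and using $|1-qu^2|\ge c$, we get $|s|^2\le Cv^2+\mathcal R$. Comparing their second absolute moments, and using $(a+b)^2\le\frac32a^2+3b^2$, we get
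$$v_1\le\frac3{2q^2}\big(qv_1+q^2|s|^2\big)+Cv^2+\mathcal R .$$
Since $3/(2q)\le3/4$ and $v=(d+8)v_1+\mathcal R$, we conclude that
$$v\le C_2v^2+\mathcal R.\tag{4.1}$$

*Step 3: continuity.* Put $v_0=1/(4C_2)$. By (4.1), $v\le2\mathcal R$ on the event $\{v\le2v_0\}$. Since $v$ is bounded, $\|\mathcal R\|_{2p}\le C\Phi^{1/2}$. Hence
$$\mathbb P(v_0\le v\le2v_0)\le C\Phi^p.\tag{4.2}$$

At height $1/\kappa$ we have $q|u|\le1/2$. Suppose the balls of radius $k+2$ about $o,x(k_1),\dots,x(k_4)$ are disjoint trees. Then the terms $j\le k$ of (2.2) vanish on the labelled ports. Therefore
$$v(E+i/\kappa)\le C4^{-k}+C(T_{k+2}+d^{2k})/N .$$
Take the least $k\ge1$ with $C4^{-k}\le v_0/2$. Lemma 2.1 gives $\mathbb P(v(E+i/\kappa)>v_0)\le CN^{-p}$.

Since $S$ is bounded and analytic, $|\partial_\eta v|\le C/\eta$. Choose heights $\eta_j=\min((1+c)^j\eta,1/\kappa)$, stopping at $1/\kappa$, such that $v$ changes by at most $v_0$ from one height to the next.

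If $v(z)>2v_0$, then either $v(E+i/\kappa)>v_0$, or $v(E+i\eta_j)\in[v_0,2v_0]$ for some $j$. Summing (4.2) over this geometric sequence gives $\mathbb P(v(z)>2v_0)\le C\Phi^p$. Thus
$$\|v\|_p\le C\Phi+C(\Phi\|v\|_p)^{1/2},$$
which proves the proposition. ∎

By (3.2), $1\wedge\|\hat R\|\le C\|S\|+1_{\Omega^c}$. Hence
$$\langle1\wedge\|\hat R\|^2\rangle=O_*(\Phi).\tag{4.3}$$
For a sufficiently large constant $C_1\ge2$, put $\beta(z)=\langle1(\Gamma_{k_1}>C_1)\rangle$. This vanishes for $\eta\ge1$. By (2.6), (4.3) and (2.7),
$$\beta=O_*(\Phi),\qquad\langle1(\Gamma_{k_1}(z)>C_1t)\rangle\le\beta(E+it\eta)\quad(t\ge1).\tag{4.4}$$

## 5. Tail bounds

We need cubic terms in $S$ to be much smaller than $\Phi$. The idea is that a large entry typically occurs alone. By (3.3), it must then come from a still larger entry one step further into the graph. Since $S$ is bounded, this cannot continue for long.

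**Proposition 5.1.**

(a) For $0<t\le1$, we have $\mathbb P(\|S\|>t)\le Ct^{-\nu}(\Phi^{3/2}+N^{-1})$.

(b) If $C_1$ is large enough, then $\mathbb E\beta\le C\Phi^{3/2}$.

*Proof.* For $0<\theta<1$, call an event *negligible* if its probability is at most $C\theta^{-4}\Phi^{3/2}$. Entries and blocks are counted up to transposition. Write $\hat R^{ef}$ for the block between pieces $e$ and $f$.

*Step 1. Outside a negligible event,*

(I) *at most one block $\hat R^{ef}$ has norm greater than $\theta$.*

Put $\sigma_{ef}=1\wedge\|\hat R^{ef}\|$. By Markov's inequality it suffices to show that $\mathbb E\sigma_{ef}^2\sigma_{e'f'}^2\le C\Phi^{3/2}$ for distinct blocks. If both blocks are diagonal, this follows from conditional independence and (4.3).

Otherwise we may assume $f\notin\{e,e',f'\}$. By (2.5), the average of $\sigma_{ef}^2$ over the piece $f$ is at most
$$w_e=1\wedge C\Phi\max_{h\in e}\Gamma_h .$$
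By (4.4), a uniform half-edge $h$ satisfies $\mathbb P(\Gamma_h>t)\le C\Phi/t$ for $t\ge C_1$. Integrating this tail gives
$$\mathbb E(1\wedge\Phi\Gamma_h)^2\le C\Phi^2.\tag{5.1}$$
Cauchy–Schwarz and (4.3) now give $\mathbb E\,w_e\sigma_{e'f'}^2\le C\Phi^{3/2}$.

*Step 2. Outside a negligible event,*

(II) *at most one entry of $S$ has modulus greater than $\theta$.*

First, the event that three columns of $S$ each contain such an entry is negligible. By exchangeability and a union bound, take these to be columns $1,2,3$. Since $S=(1-SJ)\hat R$, the same columns of $\hat R$ have norm at least $c\theta$. They belong to three different pieces, so (I) fails at a level comparable to $\theta$.

Apply this at level $c'\theta$, with $c'$ small. Outside a negligible event, all entries exceeding $c'\theta$ lie in one $2\times2$ principal submatrix. By exchangeability, take its labels to be $1,2$.

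Since $J$ vanishes on this submatrix, (3.2) gives $\hat R=S+O(c'\theta)$. If two entries of $S$ exceed $\theta$, then two of $\hat R_{11},\hat R_{12},\hat R_{22}$ exceed $\theta/2$. This is negligible by Step 1.

*Step 3: off-diagonal entries.* Put $\Theta(t)=\mathbb P(|S_{12}|>t)$, which vanishes for $t\ge C_0$. For $t\le C_0$, take $\theta=ct$ with $c$ small. On $\Omega$, under (I) and (II), we claim that
$$|S_{12}|>t\ \Longrightarrow\ |R_{k_1k_2}|>0.99t,\qquad |R_{h_0k_2}|>0.99t\ \Longrightarrow\ \max_{1\le i\le q}|S_{o_i2}|>1.3t .$$
In the first case $\|SJS\|\le C\theta$, so (3.2) applies.

In the second case, (3.3) shows that the large block of $\hat R$ is off-diagonal. All diagonal blocks therefore have norm at most $\theta$. By (3.2), $S$ must have an entry exceeding $\theta$.

Suppose this entry lies within a single piece $e$, and let $r$ be the union of the other pieces. By (3.1),
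$$(1-S^{rr}J^{rr})\hat R^{re}=S^{re}(1+J^{ee}\hat R^{ee}),\qquad(1-S^{rr}J^{rr})\hat R^{rr}=S^{rr}+S^{re}J^{ee}\hat R^{er}.$$
These give $\hat R=O(\theta)$, a contradiction.

So the large entry joins two different pieces, and $\hat R=S+O(\theta)$ by (3.2). Now (3.3) and (II) give
$$0.99t\le2^{-1/2}\max_i|S_{o_i2}|+C\theta,$$
which proves the claim.

The variables $R_{k_1k_2}$ and $R_{h_0k_2}$ have the same law. By exchangeability,
$$\Theta(t)\le q\,\Theta(1.3t)+Ct^{-4}\Phi^{3/2}+\mathbb P\big(\Omega^c,\ |R_{h_0k_2}|>0.99t\big).\tag{5.2}$$
The last term is always at most $C/N$. For $t\ge1.1$ it is at most $C\Phi^{3/2}$, as we see from the three ways in which $\Omega$ can fail.

* There is a loop at $o$. Averaging over $k_2$ with (2.5), then using (5.1) and Cauchy–Schwarz, bounds this contribution by $CN^{-1/2}\Phi$.
* The edge through $k_1$, $k_3$ or $k_4$ equals another marked edge. Given $P,h_0,k_2$, this has probability $O(1/N)$. The contribution is at most $C\Phi/N$.
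* There is no loop at $o$, and $k_2$ lies on an edge at $o$. Given $P,h_0$, this has probability $O(1/N)$. By (2.3), $|R_{h_0k_2}|\le1+C\|\hat R^{ee}\|$, where $e$ is the star. So $\|\hat R^{ee}\|\ge c$, and (4.3) bounds the contribution by $C\Phi/N$.

Iterate (5.2) until the threshold exceeds $C_0$. This takes $O(1+\log(C_0/t))$ steps and gives
$$\Theta(t)\le Ct^{-\nu}(\Phi^{3/2}+N^{-1})\quad(t\le1),\qquad\Theta(1.1)\le C\Phi^{3/2}.\tag{5.3}$$

*Step 4: diagonal entries.* Put $\Theta'(t)=\mathbb P(|S_{11}|>t)$ and $\theta=ct$. Assume $\Omega$, (II), and that all off-diagonal entries of $S$ are at most $\theta$. Then $\hat R=S+O(\theta)$, and (3.3) gives
$$|R_{h_0h_0}|\le\tfrac12\max_i|S_{o_io_i}|+C\theta .$$
Comparing with $R_{k_1k_1}$ as before,
$$\Theta'(t)\le q\,\Theta'(1.3t)+Ct^{-\nu}(\Phi^{3/2}+N^{-1}).$$
Iteration proves (a), with a larger $\nu$.

*Step 5: proof of (b).* Take $\theta$ to be a small constant. By Step 2 and (5.3), outside an event of probability $C\Phi^{3/2}$ we have $S=S_0+O(\theta)$. Here $S_0$ has at most one nonzero entry $S_{ab}$, and $|S_{ab}|\le1.1$ if $a\ne b$.

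Since $J_{aa}=0$ and $|J_{ab}|\le2^{-1/2}$,
$$|\det(1-S_0J)|=|1-J_{ab}S_{ab}|^2\ge(1-1.1/\sqrt2)^2>0 .$$
On $\Omega$, (3.1) then gives $\|\hat R\|\le C$. Hence $\Gamma_{k_1}\le C_1$ by (2.6). Finally,
$$\mathbb P(\Omega^c,\ \Gamma_{k_1}>C_1)\le C\,\mathbb E[\beta(1+T_0)]/N\le C\Phi/N.\qquad∎$$

Let $\mathcal D(z)$ be the closed disc of radius $\kappa^2\eta/4$ about $z$. Put
$$S_*(z)=\sup_{w\in\mathcal D(z)}\|S(w)\|,\qquad U=\langle\Gamma_{k_1}1(\Gamma_{k_1}>C_1)\rangle .$$

**Corollary 5.2.** We have
$$\langle S_*^2\rangle=O_*(\Phi),\qquad\langle S_*^3\rangle=O_*(\Phi\varepsilon^\delta),\qquad U=O_*(\Phi^{1+\delta}).$$
In particular, $\langle\Gamma_{k_1}\rangle=O_*(1)$.

*Proof.* Propositions 4.1 and 5.1 give
$$\mathbb E\|S\|^3\le Ct\Phi+Ct^{-\nu}\Phi\varepsilon^{1/2}.$$
Optimizing in $t$ bounds this by $C\Phi\varepsilon^\delta$. Also $\langle\|S\|^3\rangle\le Cv=O_*(\Phi)$. Interpolating between $L^1$ and $L^{2p}$ gives $\langle\|S\|^3\rangle=O_*(\Phi\varepsilon^\delta)$.

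By subharmonicity, $S_*^j$ is at most $C$ times the average of $\|S(w)\|^j$ over the disc of twice the radius. This proves the first two claims.

The same interpolation gives $\beta=O_*(\Phi^{1+\delta})$. By (4.4),
$$U\le C\sum_{j\ge0}2^j\beta(E+i2^j\eta)=O_*(\Phi^{1+\delta}).\qquad∎$$

## 6. A switching identity and the local law

Let $\pi_0$ be the transposition of the labels $\bar1$ and $2$. It performs a simple switching. Put
$$D=S_{1\bar1}-S_{12},\qquad B=(SJS)_{1\bar1}-(SJS)_{12}.$$
Since $D^{\pi_0}=-D$, every function $F$ of $P$ satisfies
$$\mathbb E[FD]=\tfrac12\mathbb E[(F-F^{\pi_0})D].\tag{6.1}$$

**Lemma 6.1.** We have
$$X=nu'\big(\langle D\rangle+\langle B\rangle+O_*(\Phi\varepsilon^\delta)\big).\tag{6.2}$$
For every permutation $\pi$,
$$X-X^\pi=\partial_z\operatorname{Tr}J(S-S^\pi)+O(S_*^2/\eta)=O(S_*/\eta).\tag{6.3}$$

*Proof.* By (2.4), $X=nu'\langle\hat R_{1\bar1}\rangle$ and $\langle\hat R_{12}\rangle=O(1/N)$.

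On $\mathcal F=\Omega\cap\{\|S\|\le c\}$, (3.1) gives $\hat R_{1\bar1}-\hat R_{12}=D+B+O(\|S\|^3)$. By Corollary 5.2, $b:=\langle1_{\mathcal F^c}\rangle=O_*(\Phi\varepsilon^\delta)$. By (2.5),
$$\langle|\hat R_{1\bar1}|1_{\mathcal F^c}\rangle\le C(b+U),\qquad\langle|\hat R_{12}|1_{\mathcal F^c}\rangle\le C(b\,\Phi\langle\Gamma_{k_1}\rangle)^{1/2}.$$
Since $D$ and $B$ are bounded, this proves (6.2).

The permutation does not change $Q$. So (2.4) and (3.1) give
$$X-X^\pi=-\partial_z\log\frac{\det(1-JS)}{\det(1-JS^\pi)} .$$
If $S_*\le c$, expand the logarithms on $\mathcal D(z)$ and apply Cauchy's estimate. If $S_*>c$, it suffices to note that $|X-X^\pi|\le C/\eta$, because $H-H^\pi$ has bounded rank. This proves (6.3). ∎

**Proof of Theorem 4.** First let $z\in\mathbb D_\kappa$. Take $p$ even and $F=\overline X|X|^{p-2}$. By (6.1), (6.3) and Corollary 5.2,
$$|\mathbb E[FD]|\le C\eta^{-1}\mathbb E\big[|X|^{p-2}\langle S_*^2\rangle\big]\le C\eta^{-1}\Phi\|X\|_p^{p-2}.$$
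Since $\langle B\rangle=O_*(\Phi)$, (6.2) gives
$$\|X\|_p^p\le C\eta^{-2}\|X\|_p^{p-2}+C\eta^{-1}\|X\|_p^{p-1}.$$
Hence $\|X\|_p\le C/\eta$.

Next let $\eta<\eta_0:=\kappa/N$, and put $z_0=E+i\eta_0$. For real $\lambda$,
$$\Big|\frac1{\lambda-z}-\frac1{\lambda-z_0}\Big|\le\frac{\eta_0}\eta\operatorname{Im}\frac1{\lambda-z_0}.$$
Since $|\mu|\le2$, the bound at $z_0$ implies the bound at $z$.

Finally let $\eta\ge2d^3$. By (2.2) and (2.4),
$$X=u'\sum_{j\ge1}u^{j-1}\operatorname{Tr}(P\Sigma)^j .$$
The trace counts cyclically non-backtracking walks, so it is at most $d^jT_j$. Lemma 2.1 gives $\|X\|_p\le C|u'|\le C/\eta^2$. ∎

## 7. Proof of the Wick formula

Objects in the lower half-plane are defined by conjugation. Let $\varepsilon$ be as in Theorem 5. By Theorem 4 we may assume $\varepsilon\le1$. After relabelling and conjugating, assume that $\eta_0$ is the smallest height and that $z:=z_0=E+i\eta_0$. Put $\Phi=(N\eta_0)^{-1}$.

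Let $\chi$ be the indicator that the graph is simple. Put
$$Y_j=\eta_jX(z_j),\qquad F=\chi\prod_{j=1}^rY_j,\qquad M=\prod_{j=1}^r(1+|Y_j|)=O_*(1).$$
Let $F_j$ be $F$ with the factor $Y_j$ omitted.

Let $\xi$ be the indicator that $\Omega$ holds and two labelled ports lie at vertices that are equal, or adjacent in $Q$. If $\xi=0$, then $\chi^\pi=\chi$ for every $\pi$. Moreover $\langle\xi\rangle\le C(1+T_1)/N$.

The bounded variable $\varsigma=\xi+\sum_{j=0}^rS_*(z_j)$ therefore satisfies $\langle\varsigma^3\rangle=O_*(\Phi\varepsilon^\delta)$. By (6.3),
$$F-F^\pi=\sum_{j=1}^rF_j(Y_j-Y_j^\pi)+O(M\varsigma^2)=O(M\varsigma).\tag{7.1}$$
Likewise $F_j-F_j^\pi=O(M\varsigma)$.

Put $m_0=m(E+i0)$ and
$$\Xi(w)=\frac qn\,\frac{m_0-m_0^{-1}}{z-w}\,1(\operatorname{Im}w<0).$$

**Lemma 7.1.** Uniformly for $w\in\bigcup_j\mathcal D(z_j)$,
$$n^{-2}\operatorname{Tr}R(z)R(w)=\Xi(w)+O_*(\Phi\varepsilon).$$

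*Proof.* A tilde denotes evaluation at $w$. We have $\iota W\tilde W\iota^T=\ell(H)$, where
$$\ell(x)=\frac{d(1+u\tilde u)+(m+\tilde m)x}{(1-u^2)(1-\tilde u^2)} .$$
Expand $\operatorname{Tr}R\tilde R$ using (2.1). Each term with at most one Green function is
$$O(N+|\operatorname{Tr}G|+|\operatorname{Tr}\tilde G|)=O_*(N).$$
The remaining term is $(\mu\tilde\mu)^{-1}\operatorname{Tr}G\tilde G\,\ell(H)^2$. Replacing $\ell(H)$ by $\ell(z)$ costs another $O_*(N)$, since the difference of the squares is divisible by $H-z$.

Next,
$$\operatorname{Tr}G\tilde G=N\frac{\mu-\tilde\mu}{z-w}+\frac{X(z)-X(w)}{z-w}.$$
The last term is $O_*(\eta_0^{-2})$ by Theorem 4, with Cauchy's estimate when $|z-w|\le c\eta_0$. Thus
$$n^{-2}\operatorname{Tr}R\tilde R=\frac{\ell(z)^2}{nd}\,\frac{\tilde\mu^{-1}-\mu^{-1}}{z-w}+O_*(N^{-1}+\Phi^2).$$

If $\operatorname{Im}w>0$, the difference quotient is bounded and we are done.

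If $\operatorname{Im}w<0$, then $|z-E|+|w-E|\le3|z-w|$. We may therefore evaluate the numerator at $z=E+i0$, $w=E-i0$, at a cost $O(1/N)$. There $m\tilde m=1$ and $m+\tilde m=-E$, so
$$\ell(E)=\frac{d^2/q-E^2}{d^2/q^2-E^2/q}=q,\qquad\tilde\mu^{-1}-\mu^{-1}=\frac dq(m_0-m_0^{-1}).\qquad∎$$

**Lemma 7.2.** Let $F'\in\{F,F_1,\dots,F_r\}$ and $w\in\bigcup_j\mathcal D(z_j)$. Up to an error $O(\Phi\varepsilon^\delta)$, the expectation $\mathbb E[F'S_{ab}(z)S_{a'b'}(w)]$ equals

* $\Xi(w)\,\mathbb EF'$, if $\{a,b\}=\{a',b'\}$ and $a\ne b$;
* $0$, if neither of the sets $\{a,b\}$, $\{a',b'\}$ contains the other.

*Proof.* By exchangeability and (7.1), permuting the labels in the product changes the expectation by $O(\mathbb EM\varsigma^3)=O(\Phi\varepsilon^\delta)$. So assume that all the labels lie in $\{1,2,3,4\}$. Distinct labels then refer to independent uniform half-edges.

*Replacing $S$ by $\hat R$.* On $\mathcal F=\Omega\cap\{\varsigma\le c\}$, the replacement changes the product by $O(\varsigma^3)$. Also $\langle1_{\mathcal F^c}\rangle=O_*(\Phi\varepsilon^\delta)$. It remains to prove
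$$\langle|\hat R_{ab}(z)\hat R_{a'b'}(w)|1_{\mathcal F^c}\rangle=O_*(\Phi\varepsilon^\delta).\tag{7.2}$$
Write $\Gamma\le C_1+\Gamma1(\Gamma>C_1)$. Independence and Corollary 5.2 give
$$\langle\Gamma_{k_1}\Gamma_{k_2}1_{\mathcal F^c}\rangle=O_*(\Phi\varepsilon^\delta),\tag{7.3}$$
where each factor may be evaluated at $z$ or $w$.

For $K\ge1$ put $w'=\operatorname{Re}w+iK\operatorname{Im}w$. The spectral theorem and Cauchy–Schwarz give
$$|G_{xy}(w)|\le|G_{xy}(w')|+K\,|\operatorname{Im}G_{xx}(w)\operatorname{Im}G_{yy}(w)|^{1/2}.$$
The Ward identity and Theorem 4 give $N^{-2}\sum_{x,y}|G_{xy}(w')|^2=O_*(\Phi/K)$. So by (2.1) and (7.3),
$$\langle|\hat R_{12}(w)|^21_{\mathcal F^c}\rangle=O_*(N^{-1}+\Phi/K+K^2\Phi\varepsilon^\delta).$$
Take $K=\varepsilon^{-\delta/3}$ and then decrease $\delta$. The right side becomes $O_*(\Phi\varepsilon^\delta)$. The same bound holds at $z$.

This proves (7.2) for two off-diagonal entries, and (7.3) proves it for two diagonal entries. In the mixed case the three labels are distinct, and the product is bounded by an expression of the form $C\Gamma_{k_3}(1+|\hat R_{12}|^2)$. Split $\Gamma_{k_3}$ as above, and use independence and (2.5).

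*Evaluating the average.* In the first case of the lemma, the average of the product is $n^{-2}\operatorname{Tr}R(z)R(w)$, and Lemma 7.1 applies.

In the second case, suppose both entries are diagonal. The average is then $n^{-2}\operatorname{Tr}R(z)\operatorname{Tr}R(w)=O_*(\Phi^2)$, by (2.4) and Theorem 4.

Otherwise some off-diagonal entry has a label that occurs nowhere else. By the last identity in (2.4), averaging over that label gives a factor $O(1/N)$. The average modulus of the other entry is $O_*(1)$ by (2.5). ∎

**Proof of Theorem 5.** By (6.2),
$$\mathbb E[Y_0F]=\eta_0nu'(z)\big(\mathbb E[FD]+\mathbb E[FB]\big)+O(\varepsilon^\delta).$$

The monomials in $B$ are $S_{1a}S_{bb'}$, where $b'\in\{\bar1,2\}$ and $a\ne b$ lie in a common piece. Each is covered by Lemma 7.2 with $w=z$. Since $\Xi(z)=0$, we get $\mathbb E[FB]=O(\Phi\varepsilon^\delta)$.

For the other term, note that
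$$\operatorname{Tr}J(S-S^{\pi_0})=2u\,(S_{1\bar1}+S_{2\bar2}-S_{12}-S_{\bar1\bar2}).$$
By (6.1), (7.1) and (6.3),
$$\mathbb E[FD]=\sum_{j=1}^r\eta_j\,\partial_w\,\mathbb E\big[F_j\,D(z)\,u(w)\,(S_{1\bar1}+S_{2\bar2}-S_{12}-S_{\bar1\bar2})(w)\big]\Big|_{w=z_j}+O(\Phi\varepsilon^\delta).$$
By Lemma 7.2, the inner expectation equals $2u(w)\Xi(w)\mathbb EF_j+O(\Phi\varepsilon^\delta)$ on $\mathcal D(z_j)$. By Cauchy's estimate, applying $\eta_j\partial_w$ preserves the size of the error.

For $\operatorname{Im}w<0$ we have $q\,u'(z)u(w)=m_0/(1-m_0^2)+O(|z-w|)$. Hence
$$2nu'(z)u(w)\Xi(w)=-\frac2{z-w}+O(1).$$
Differentiating in $w$, again with Cauchy's estimate, we obtain
$$\mathbb E[Y_0F]=\sum_{j=1}^r\eta_0\eta_j\mathcal K(z_0,z_j)\,\mathbb EF_j+O(\varepsilon^\delta).$$
The coefficients $\eta_0\eta_j\mathcal K(z_0,z_j)$ are bounded. Induct on $r$ and divide by $\mathbb E\chi\ge c$. ∎

## 8. Proofs of the limit theorems

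From now on, expectations refer to the uniform simple graph.

### Proof of Theorem 1

Write $\zeta=s+it$. Let $\vartheta$ be smooth, supported in $[-1,1]$, and equal to $1$ near $0$. Put
$$\tilde g(\zeta)=\vartheta(t)\sum_{j=0}^kg^{(j)}(s)\frac{(it)^j}{j!}.$$
By the Helffer–Sjöstrand formula, the statistic in Theorem 1 equals
$$\frac1\pi\int_{\mathbb C}\bar\partial\tilde g(\zeta)\,\eta X(E+\eta\zeta)\,d^2\zeta .$$

If $g\in C_c^2$, take $k=1$. Then $\bar\partial\tilde g$ has compact support and is $O(|t|)$. On that support, Theorem 4 gives $\|\eta X(E+\eta\zeta)\|_p\le C/|t|$.

If $g$ is Schwartz, then $|\bar\partial\tilde g|\le C_k(|t|/(1+|s|))^k$. For $|t|\le1$, Theorem 4 gives
$$\|\eta X(E+\eta\zeta)\|_p\le C\big((1+|s|)/|t|\big)^C.$$
This is immediate if $\eta|s|\le\kappa/2$. Otherwise apply Theorem 4 with $c|t|/(1+|s|)$ in place of $\kappa$. We take $k$ large, depending on the moment considered.

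In both cases, dominated convergence and Theorem 5 show that all moments converge to those of a centered Gaussian with variance
$$\frac1{\pi^2}\iint\bar\partial\tilde g(\zeta)\,\bar\partial\tilde g(\zeta')\,\mathcal K(\zeta,\zeta')\,d^2\zeta\,d^2\zeta' .$$
For $\operatorname{Im}\zeta>0>\operatorname{Im}\zeta'$ we have $\mathcal K(\zeta,\zeta')=2\int_0^\infty y\,e^{iy(\zeta-\zeta')}dy$. Stokes' theorem gives
$$\frac1\pi\int_{\pm\operatorname{Im}\zeta>0}\bar\partial\tilde g(\zeta)\,e^{\pm iy\zeta}\,d^2\zeta=\pm\frac{\widehat g(\mp y)}{2\pi i}.$$
The variance is therefore $\pi^{-2}\int_0^\infty y|\widehat g(y)|^2dy=V_g$. ∎

### The logarithm and the counting function

We have $L(E+i\eta)=i\int_\eta^\infty X(E+is)\,ds$. For real $t$,
$$1(t\le0)+\frac1\pi\arg(t-i)+\frac1\pi\operatorname{Re}\frac1{t-i}=O\Big(\operatorname{Im}\frac1{t-i}\Big).$$
Put $t=N(x-E)$ and integrate against $\sum_j\delta_{\lambda_j}-N\varrho$. Theorem 4 at $E+i/N$ gives, for $|E|\le2-\kappa$,
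$$\mathcal N((-\infty,E])-N\varrho((-\infty,E])=-\frac1\pi\operatorname{Im}L(E+i/N)+O_*(1).\tag{8.1}$$

For $N^{-1}\le\eta_-<\eta_+\le1$ put
$$\tilde L(E)=i\int_{\eta_-}^{\eta_+}X(E+is)\,ds .$$
Integrating Theorem 5 shows that the joint moments of order $r$ of these variables and their conjugates obey Wick's rule, up to an error
$$C\log^r(\eta_+/\eta_-)\,\big(\eta_++(N\eta_-)^{-1}\big)^\delta.\tag{8.2}$$
Two unconjugated variables pair to zero. The pairing of $\tilde L(E)$ with $\overline{\tilde L(E')}$ is
$$\int_{\eta_-}^{\eta_+}\!\!\int_{\eta_-}^{\eta_+}\frac{2\,ds\,dt}{(s+t-i(E-E'))^2}=2\log\frac{\eta_++|E-E'|}{\eta_-+|E-E'|}+O(1).\tag{8.3}$$

### Proof of Theorem 2

For $N^{-1}\le s\le1$, Theorem 5 with one factor gives
$$|\mathbb EX(E+is)|\le Cs^{-1}\big(s+(Ns)^{-1}\big)^\delta .$$
With Theorem 4 for $s\ge1$, this shows $\mathbb EL(E+i/N)=O(1)$. The formula for the mean follows from (8.1).

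Put $\mathcal L=\log(N|I|)$ and $\Lambda=\exp(\mathcal L^{1/3})$. Choose $\eta_-=\Lambda/N$ and $\eta_+=|I|/\Lambda$. We claim that
$$L(E_2+i/N)-L(E_1+i/N)=\tilde L(E_2)-\tilde L(E_1)+O_*(\mathcal L^{1/3}).$$
By Theorem 4, the heights in $[1/N,\eta_-]$ and $[\eta_+,|I|]$ contribute $O_*(\log\Lambda)$, and the heights above $1$ contribute $O_*(1)$. For $|I|\le s\le1$, Cauchy's estimate gives
$$X(E_2+is)-X(E_1+is)=O_*(|I|/s^2).$$
This integrates to $O_*(1)$, which proves the claim.

The error (8.2) tends to zero. By (8.3), the pairing of $\tilde L(E_2)-\tilde L(E_1)$ with its conjugate is $(4+o(1))\mathcal L$. So its imaginary part, divided by $\sqrt{2\mathcal L}$, has asymptotically standard Gaussian moments. Now apply (8.1). ∎

### Proof of Theorem 3

(a) Take $\Lambda=\exp((\log N)^{1/3})$, $\eta_-=\Lambda/N$ and $\eta_+=1/\Lambda$. By Theorem 4,
$$L(E_a+i/N)=\tilde L(E_a)+O_*((\log N)^{1/3}).$$
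The error (8.2) tends to zero, and (8.3) equals $(2c_{ab}+o(1))\log N$. The method of moments proves (a).

(b) Fix real numbers $x_a$ and put
$$E_a=\gamma_{i_a}+\frac{x_a\sqrt{\log N}}{\pi N\rho(\gamma_{i_a})}.$$
These energies satisfy the hypothesis of (a), with a smaller $\kappa$ and the same $c_{ab}$. Also
$$N\varrho((-\infty,E_a])=i_a+x_a\sqrt{\log N}/\pi+o(1).$$
We have $\lambda_{i_a}\le E_a$ if and only if $\mathcal N((-\infty,E_a])\ge i_a$. So (b) follows from (a) and (8.1).

(c) Put $t_j=N(\lambda_j-E)$. Since $\rho$ is bounded,
$$\log|\det(H-E)|-N\int\log|x-E|\,\varrho(dx)=\operatorname{Re}L(E+i/N)-\frac12\sum_j\log(1+t_j^{-2})+O(1).$$

The main theorem of [12] states that, for fixed $d\ge3$ and fixed $E\in(-2,2)$, the point process $\sum_j\delta_{\pi\rho(E)t_j}$ converges in law, for the vague topology, to the $\mathrm{Sine}_1$ process of intensity $1/\pi$. Hence
$$\limsup_{N\to\infty}\mathbb P\big(\min_j|t_j|\le a\big)\le Ca\qquad(0<a<1).$$
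Off this event,
$$\sum_j\log(1+t_j^{-2})\le2a^{-2}N^{-1}\operatorname{Im}\operatorname{Tr}G(E+i/N).$$
By Theorem 4, the sum is therefore bounded in probability. Part (a) completes the proof. ∎
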